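\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{{\rm d}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Semiclassical dynamics with self-generated fields:\\
from the many-body Maxwell--Pauli equations to Vlasov--Maxwell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
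\maketitle

\begin{abstract}
We study $N$ electrons with Pauli kinetic energy and Coulomb repulsion, coupled
to the classical electromagnetic field that they generate. Neither the charges
nor the field are regularized. In the limit $N\sim h^{-3}\to\infty$ we prove
that a Fermi sea evolves according to the Vlasov--Maxwell equations as long as
the classical Fermi surface stays regular. When the repulsion is replaced by
its mean field, we also prove convergence to smooth solutions and, for
arbitrary data of bounded energy, convergence along a subsequence to a global
weak solution. The quantum field is controlled only through its energy.
\end{abstract}

\section{Introduction}

The ground state energy of free fermions that generate their own magnetic field
$B=\nabla\times A$ is the infimum over $A$ of
$$
\Tr\big(T_h(A)-V\big)_-+\beta\int B^2 .
$$
Here $x_-=\min\{x,0\}$, and
$$
T_h(A)=(\sigma\cdot\Pi)^2=\Pi^2+h\,\sigma\cdot B,\qquad \Pi=-ih\nabla+A,
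$$
is the Pauli operator on $L^2(\R^3;\C^2)$. Erd\H os, Fournais and Solovej found
the behavior of this energy to second order as $h\to0$ \cite{EFS2}, and used it
to prove the Scott correction for electrons with Coulomb repulsion
\cite{EFS3}; see also \cite{EFS1,Iv}. The problem differs from ordinary
magnetic semiclassics because the energy controls the field only in $L^2$.

The minimizers solve the stationary Maxwell--Pauli equations. This paper is
about the time dependent equations, with $\beta\sim h^{-3}$. Macroscopic
currents then make the field a leading order effect, and the expected limit is
the Vlasov--Maxwell system.

Fix $V\in C_0^\infty(\R^3;\R)$ and set $\e=(2\pi h)^3$ and
$W(x)=(4\pi|x|)^{-1}$. A state is a unit vector
$\Psi\in\bigwedge^NL^2(\R^3;\C^2)\otimes\C^n$. No operator acts on the last
factor. It is included, with arbitrary $n$, to allow mixed states. Let $\gamma$
be the one-body density matrix, so that $0\le\gamma\le1$ and $\Tr\gamma=N$.
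With $\tr$ denoting the trace on $\C^2$, the density and the current are
$$
\varrho=\e\tr\gamma(x,x),\qquad
J=j+\tfrac h2\nabla\times\big(\e\tr\sigma\gamma(x,x)\big),\qquad
j=\e\,{\rm Re}\tr(\Pi\gamma)(x,x).
$$
The {\it many-body model} and the {\it mean field model} have the Hamiltonians
\begin{align*}
H^{\rm MB}&=\sum_{i=1}^N\big(\tfrac12T_h(A)-V\big)_i+\e\sum_{i<k}W(x_i-x_k),\\
H^{\rm MF}&=\sum_{i=1}^N\big(\tfrac12T_h(A)-V+W*\varrho\big)_i .
\end{align*}
In both models the Maxwell--Pauli equations in the gauge $\nabla\cdot A=0$ read
\begin{equation}\label{MP}
ih\partial_t\Psi=H\Psi,\qquad \partial_tE=\nabla\times B+J,\qquad
E=-\partial_tA-\nabla V+\nabla W*\varrho ,
\end{equation}
and the energy is
\begin{equation}\label{energy}
\cE_h=\frac\e2\Tr T_h(A)\gamma
+\frac12\int\big(|\partial_tA|^2+B^2+|\nabla V|^2\big)-\int V\varrho+\cU .
\end{equation}
Here $\cU=\e^2\langle\Psi,\sum_{i<k}W(x_i-x_k)\Psi\rangle$ in the many-body
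model and $\cU=\frac12\|\nabla W*\varrho\|_2^2$ in the mean field model.

By a {\it solution} we mean a distributional solution for $t\ge0$ with
$\Psi\in C_tL^2\cap L^\infty_tH^1$, with $A$ and $\partial_tA$ bounded and
weakly continuous in $\dot H^1$ and $L^2$ respectively, and with
$\cE_h(t)\le\cE_h(0)$. Solutions exist for all data of finite energy
(Proposition~\ref{prop:quantum}). Our results apply to every solution, so
uniqueness is not needed.

To compare with classical mechanics we use the gauge invariant Wigner function
\cite{St}. For a kernel $k$ and $x_\pm=x\pm hy/2$, let
\begin{equation}\label{Wdef}
\cW[k](x,y)=\e\, e^{i\Phi(x,y)}k(x_+,x_-),\qquad
\Phi(x,y)=\int_{-1/2}^{1/2}y\cdot A(x+shy)\,\rd s .
\end{equation}
We put $w_h=\cW[\gamma]$ and
$F_h(x,v)=(2\pi)^{-3}\int w_h(x,y)e^{-iv\cdot y}\rd y$. This is a $2\times2$
matrix, and $\|F_h\|_2^2=\e\Tr\gamma^2$ in the Hilbert--Schmidt norm.

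The Vlasov--Maxwell system for a phase space density $f(t,x,v)$ is
\begin{gather}
\partial_tf+v\cdot\nabla_xf-(E+v\times B)\cdot\nabla_vf=0,\label{Vlasov}\\
\partial_tE=\nabla\times B+j_f,\quad \partial_tB=-\nabla\times E,\quad
\nabla\cdot E=-\varrho_f-\Delta V,\quad\nabla\cdot B=0,\label{Maxwell}
\end{gather}
where $\varrho_f=\int f\,\rd v$ and $j_f=\int vf\,\rd v$. Its energy is
$$
\cE(f,E,B)=\frac12\iint v^2f+\frac12\int(E^2+B^2).
$$
A {\it weak solution} is a distributional solution with $0\le f\le2$ and with
bounded mass and energy, which is weakly continuous in time.

Let $(f_*,E_*,B_*)$ be a weak solution on $[0,T]$ with bounded fields, and let
$$
\cD=\partial_t+v\cdot\nabla_x-(E_*+v\times B_*)\cdot\nabla_v .
$$
We call it a {\it regular Fermi sea} if $f_*=2\cdot{\bf 1}_{\{G<0\}}$ for a
function $G$ with the following properties:
\begin{itemize}
\item[(R1)] $G-1-v^2/2$ is Lipschitz and compactly supported in
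$[0,T]\times\R^6$;
\item[(R2)] $|\cD G|\le C|G|$ almost everywhere;
\item[(R3)] $|\{v:|G(t,x,v)|\le\delta\}|\le C\delta$ for all $t,x$ and
$0<\delta<1/2$.
\end{itemize}
Thus the Fermi surface moves with the classical flow and the local density of
states on it is bounded. Regular Fermi seas exist locally in time for data of
Thomas--Fermi type, $\{|v-u_0(x)|<a(x)\}$ with smooth $a$ and $u_0$
(Proposition~\ref{prop:sea}). Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(f_*,E_*,B_*)$ be a weak solution on $[0,T]$ with bounded fields. Consider
solutions of \eqref{MP} in one of the two situations:
\begin{itemize}
\item[(a)] $f_*$ is a regular Fermi sea, and the model is the many-body model or
the mean field model;
\item[(b)] $f_*$ is $C^1$ with compact support, and the model is the mean field
model.
\end{itemize}
Assume that, as $h\to0$, we have $\e N\to\iint f_*(0)$,
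$\limsup\cE_h(0)\le\cE(f_*,E_*,B_*)|_{t=0}$, and
\begin{equation}\label{conv}
\big\|F_h(t)-\tfrac12f_*(t)I\big\|_2+\|E_h(t)-E_*(t)\|_2+\|B_h(t)-B_*(t)\|_2\to0
\end{equation}
for $t=0$. Then \eqref{conv} holds for every $t\in[0,T]$.
\end{theorem}

The assumptions on the data can always be met, in case (a) by Slater
determinants (Proposition~\ref{prop:data}). In the mean field model there is
also a result without any regularity assumption or restriction on time.

\begin{theorem}\label{thm:global}
Consider solutions of the mean field model with $\e N\le C$ and $\cE_h(0)\le C$.
Every sequence $h\to0$ has a subsequence along which $F_h(t)$, $E_h(t)$ and
$B_h(t)$ converge weakly in $L^2$ for all $t\ge0$. The limit $(\tr F,E,B)$ is a
global weak solution of \eqref{Vlasov}--\eqref{Maxwell} with energy at most
$\lim\cE_h(0)$, and
\begin{equation}\label{spin}
\partial_tF+v\cdot\nabla_xF-(E+v\times B)\cdot\nabla_vF
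=-\tfrac i2[\sigma\cdot B,F].
\end{equation}
\end{theorem}

Without magnetic fields, the limit from the Hartree equation to weak solutions
of Vlasov--Poisson is due to Lions and Paul \cite{LP} and to Markowich and
Mauser \cite{MM}; see \cite{LS} for strong convergence. External magnetic
fields are treated in \cite{Mo,CY}. For self-generated fields, Leopold and
Saffirio \cite{LeS} start from the Maxwell--Schr\"odinger equations with
extended charges and obtain a regularized Vlasov--Maxwell system, and
\cite{YMM} gives a fluid limit in a magnetostatic approximation. The
introduction of \cite{BP} reviews this work.

On the many-body side, Vlasov and Hartree--Fock dynamics were derived for
regular interactions in \cite{NS,Sp,BPS}. For singular interactions,
\cite{CLS} covers $|x|^{-a}$ with $a<1/2$ without a cutoff, \cite{PRSS} covers
the Coulomb case under an assumption on the Hartree--Fock evolution, and
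\cite{GP,BP} cover Coulomb systems whose limit has a single velocity at each
point. We know of no earlier derivation of the unregularized Vlasov--Maxwell
system from either model.

The proof uses the Pauli principle in three ways. First, it gives enough
integrability to run the compactness argument of DiPerna and Lions \cite{DL} on
$w_h$. Velocity averaging originates in \cite{GLPS} and was studied for Wigner
equations in \cite{GM}. The new point here is the treatment of the Lorentz
force, which is a product of two weakly convergent $L^2$ functions. Second,
applied to the state conditioned on the position of one electron, it makes the
Coulomb force uniformly integrable. Third, as in the static work of Fournais,
Lewin and Solovej \cite{FLS}, it forces the limiting random density to satisfy
$0\le m\le2$ almost surely. This makes a modulated energy in the spirit of
\cite{Br} coercive at a Fermi sea.

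We obtain no rate of convergence. In the many-body model we do not treat smooth
$f_*$ or point nuclei. The field is classical throughout.

\section{Limit points}

Both theorems follow from a description of all limit points. In the many-body
model the limit is at first a random density $m(x,v)$ with mean $f$. Each
realization carries its own Coulomb field, so we define
$$
E_m=E+\nabla W*(\varrho_m-\varrho_f).
$$

\begin{theorem}[Limit points]\label{thm:limit}
In either model, let $h\to0$ along a sequence with $\e N\le C$ and
$\cE_h(0)\to e<\infty$. Along a subsequence, $F_h(t)$, $E_h(t)$ and $B_h(t)$
converge weakly in $L^2$ for every $t\ge0$. The limits $F,E,B$ are weakly
continuous in $t$, and $f=\tr F$ has the following properties.
\begin{itemize}
\item[(i)] $0\le f\le2$, $\iint f(t)\le\liminf\e N$, and \eqref{Maxwell} holds.
\item[(ii)] $\cE(f,E,B)\le e$ for every $t$. If equality holds at time $t$ and
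$\e N\to\iint f(t)$, then $E_h(t)$ and $B_h(t)$ converge strongly in $L^2$.
\item[(iii)] For any $T>0$ there is a measurable family
$(\bP_t)_{0\le t\le T}$ of probability measures on densities $0\le m\le2$ such
that, for almost every $t$,
$$
\bE_t\,m=f(t),\qquad \bE_t\,\cE(m,E_m,B)\le e ,
$$
and, for every compactly supported Lipschitz function $\zeta(t,x,v)$,
\begin{equation}\label{weak}
\frac{\rd}{\rd t}\iint\zeta f=\bE_t\iint\Big(\partial_t\zeta+v\cdot\nabla_x\zeta
-(E_m+v\times B)\cdot\nabla_v\zeta\Big)m .
\end{equation}
\end{itemize}
In the mean field model (iii) holds with $m=f(t)$, and \eqref{spin} holds.
\end{theorem}

Theorem~\ref{thm:global} is the mean field case of this statement. We prove
Theorem~\ref{thm:limit} in Sections~\ref{sec:wigner}--\ref{sec:ident}.

\subsection{Proof of the Main Theorem~\ref{thm:main}}

Take any limit point from Theorem~\ref{thm:limit}. It agrees with
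$(f_*,E_*,B_*)$ at $t=0$. Since $f_*$ has compact support and the fields
$E_*,B_*$ are bounded, the mass and the energy $\cE_*$ of this solution are
conserved. Hence $e\le\cE_*$ and $\iint f\le\iint f_*$.

We also have
\begin{equation}\label{L2}
\limsup\|F_h(t)\|_2^2\le\tfrac12\|f_*(t)\|_2^2 .
\end{equation}
In case (a) this follows from $\Tr\gamma^2\le N$. In case (b) both sides are
constant in time. For the left side, note that the kernel of $\gamma$ lies in
$L^\infty_tH^1(\R^6)$ and that its equation is generated by a symmetric form on
$H^1(\R^6)$.

\medskip
{\it Step 1: The modulated energy.} Let $G=1+v^2/2+\Gamma$, with $\Gamma$
Lipschitz and compactly supported, say in $\{|v|\le R\}$. Suppose that
\begin{equation}\label{grad}
f_*\nabla_vG=\nabla_v\Lambda\quad\mbox{for a compactly supported Lipschitz
function }\Lambda .
\end{equation}
Define
$$
\cH(t)=\iint G(f-f_*)+\frac12\bE_t\|E_m-E_*\|_2^2+\frac12\|B-B_*\|_2^2 .
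$$
Expanding the squares and using $\bE_tE_m=E$ together with the bounds on mass
and energy, we find for almost every $t$ that
$$
\cH(t)\le X(t):=\iint\Gamma(f-f_*)
-\int\big[(E-E_*)\cdot E_*+(B-B_*)\cdot B_*\big].
$$
The function $X$ is continuous and $X(0)=0$. Maxwell's equations, mollified in
$x$, show that the derivative of the last integral is
$$
\int(j_f-j_{f_*})\cdot E_*+\int(E-E_*)\cdot j_{f_*} .
$$
Put $L_m=E_m-E_*+v\times(B-B_*)$. Since $\nabla_v\cdot L_m=0$, condition
\eqref{grad} gives
$$
\int L_m\cdot\nabla_v\Gamma\,f_*\,\rd v=-(E_m-E_*)\cdot j_{f_*} .
$$
Moreover $\cD G=\cD\Gamma-v\cdot E_*$. Using \eqref{weak} with $\zeta=\Gamma$,
and \eqref{Vlasov} for $f_*$, we obtain
$$
X'=\iint(\cD G)(f-f_*)-\bE_t\iint L_m\cdot\nabla_v\Gamma\,(m-f_*).
$$
With $q_m(x)=\int_{|v|\le R}|m-f_*|\,\rd v$ it follows that
\begin{equation}\label{Xprime}
X'\le\iint(\cD G)(f-f_*)
+C\,\bE_t\Big(\|E_m-E_*\|_2^2+\|B-B_*\|_2^2+\|q_m\|_2^2\Big).
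\end{equation}

{\it Step 2: Case (a).} Take $G$ from (R1)--(R3). Then \eqref{grad} holds with
$\Lambda=2\min\{G,0\}$. Because $0\le m\le2$,
$$
G(m-f_*)=|G|\,|m-f_*| .
$$
So $\cH\ge0$, and by (R2) the first term in \eqref{Xprime} is at most $C\cH$.
By (R3), for every $\delta>0$,
$$
q_m(x)\le C\delta+\delta^{-1}\int|G|\,|m-f_*|\,\rd v .
$$
Optimizing in $\delta$ gives $\bE_t\|q_m\|_2^2\le C\iint G(f-f_*)$. Hence
$X'\le C\cH\le CX$, and $\cH=0$ almost everywhere by Gronwall's lemma.

\medskip
{\it Step 3: Case (b).} Here $m=f$. Let
$g=\max\{e^{-\lambda t}(1+|x|+|v|)-R_0,\,0\}$. For large $\lambda$ we have
$\cD g\le0$, and we then choose $R_0$ so large that $g=0$ near $\supp f_*$. Take
a smooth compactly supported cutoff $0\le\chi\le1$ equal to one on $\{g\le1\}$,
and set
$$
\eta=\chi g+(1-\chi)(1+v^2/2),\qquad G=\eta-f_* .
$$
Then $\cD G=\cD\eta\le C\eta$, and \eqref{grad} holds with $\Lambda=-f_*^2/2$.
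By \eqref{L2} we have $\|f\|_2\le\|f_*\|_2$, and therefore
$$
\iint G(f-f_*)\ge\iint\eta f+\frac12\|f-f_*\|_2^2 .
$$
Since $\|q_f\|_2\le C\|f-f_*\|_2$, we again get $X'\le C\cH\le CX$ and $\cH=0$.

\medskip
{\it Step 4: Strong convergence.} In both cases $(f,E,B)=(f_*,E_*,B_*)$ for
almost every $t$, and hence for every $t$ by weak continuity. By
Theorem~\ref{thm:limit}(ii) we have $e=\cE_*$, and the fields converge strongly.
Finally, \eqref{L2} gives
$$
\big\|F_h-\tfrac12f_*I\big\|_2^2
=\|F_h\|_2^2-\iint f_*\tr F_h+\tfrac12\|f_*\|_2^2\to0 .
$$
The limit does not depend on the subsequence. This proves
Theorem~\ref{thm:main}. \qed

\section{The equation for the Wigner function}\label{sec:wigner}

We now turn to Theorem~\ref{thm:limit}. Constants are independent of $h\le1$,
and the subscript $h$ is dropped in this section and the next.

\subsection{Consequences of the Pauli principle}

\begin{lemma}\label{lm:pauli}
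Let $0\le\gamma\le1$ be any density matrix. Set $\cT[\gamma]=\e\Tr\Pi^2\gamma$,
$w=\cW[\gamma]$, $u^+=\cW[\Pi\gamma]$ and $u^-=\cW[\gamma\Pi]$. Then
\begin{gather}
\int\varrho^{5/3}\le C\cT,\qquad\|\varrho\|_2\le Ch^{-3/4}\cT^{3/4},\label{LT}\\
|w|^2,\ |\tr w|^2\le\varrho(x_+)\varrho(x_-),\qquad
\int|w|^2\,\rd y\le C\varrho(x_\pm),\label{wy}\\
\|u^\pm\|_2^2+\|w\|_{8/3}^{8/3}\le C\cT .\label{w83}
\end{gather}
In the $y$-integral in \eqref{wy} the variable $x_+$, respectively $x_-$, is
held fixed.
\end{lemma}

\begin{proof}
The first bound is the Lieb--Thirring inequality, which holds for arbitrary $A$
\cite{LiS}. The diamagnetic and Sobolev inequalities give
$\|\varrho\|_3\le Ch^{-2}\cT$. Interpolation gives the second bound in
\eqref{LT}.

The pointwise bounds follow from the Schwarz inequality. At fixed $x_\pm$, the
$y$-integral equals $(2\pi)^3\e\tr\gamma^2(x_\pm,x_\pm)$, and
$\gamma^2\le\gamma$. In the same way
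$\|u^\pm\|_2^2=(2\pi)^3\e\Tr\Pi^2\gamma^2\le C\cT$.

At fixed $x_+$, the diamagnetic inequality gives $|\nabla_y|w||\le|u^-|$. By the
H\"older and Sobolev inequalities in $y$,
$$
\int|w|^{8/3}\,\rd y\le C\varrho(x_+)^{5/6}\Big(\int|u^-|^2\,\rd y\Big)^{1/2}.
$$
Integrate over $x_+$ and use \eqref{LT}.
\end{proof}

By \eqref{LT},
\begin{equation}\label{zeeman}
\big|\e\Tr T_h(A)\gamma-\cT\big|\le h\int|B|\varrho
\le Ch^{1/4}\|B\|_2\,\cT^{3/4}.
\end{equation}
The bounds on $\e N$ and $\cE_h$ therefore imply, uniformly in $t$, that
\begin{equation}\label{apriori}
\cT+\cU+\|E\|_2+\|B\|_2+\|A\|_6+\|\varrho\|_1+\|\varrho\|_{5/3}+\|j\|_{5/4}\le C .
\end{equation}
In particular $w$ is bounded in $L^2\cap L^{8/3}$, and $u^\pm$ is bounded in
$L^2$.

\subsection{The transport equation}

For a function $g$ on $\R^3$ we denote its averages along a segment by
$$
g^{(k)}(x,y)=\int_{-1/2}^{1/2}s^kg(x+shy)\,\rd s,\qquad k=0,1 .
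$$
Note that $\|g^{(k)}(\cdot,y)\|_2\le\|g\|_2$ for every $y$. From
$\nabla(y\cdot A)=(y\cdot\nabla)A+y\times B$ we obtain
$$
\nabla_x\Phi=\frac{A(x_+)-A(x_-)}h+y\times B^{(0)},\qquad
\nabla_y\Phi=\frac{A(x_+)+A(x_-)}2+h\,y\times B^{(1)} .
$$
Hence, for a kernel $k$,
\begin{equation}\label{rules}
\begin{split}
\cW\big[h^{-1}[\Pi,k]\big]&=\big(-i\nabla_x-y\times B^{(0)}\big)\cW[k],\\
\cW\big[\tfrac12(\Pi k+k\Pi)\big]&=\big(-i\nabla_y-h\,y\times B^{(1)}\big)\cW[k].
\end{split}
\end{equation}
In particular, $u=\frac12(u^++u^-)$ satisfies
\begin{equation}\label{u}
u=-i\nabla_yw-h\,(y\times B^{(1)})\,w .
\end{equation}

In the many-body model, let $\gamma_z$ be the one-body density matrix of the
other $N-1$ electrons, given that one electron is at $z$. The conditional state
is again antisymmetric, so
\begin{equation}\label{cond}
0\le\gamma_z\le1,\qquad \int\varrho(z)\gamma_z\,\rd z=\e(N-1)\gamma .
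\end{equation}
Let $\varrho_z$ be the density of $\gamma_z$, let $w_z=\cW[\gamma_z]$, and define
$$
\cC[U]=\int\frac{U(x_+-z)-U(x_--z)}h\,w_z(x,y)\,\varrho(z)\,\rd z .
$$

Now write down the equation for $\gamma$, use
$\frac12[\Pi^2,\gamma]=\sum_l[\Pi_l,\frac12(\Pi_l\gamma+\gamma\Pi_l)]$, and apply
\eqref{rules}. The result is
\begin{equation}\label{eq}
\begin{split}
i\partial_tw+i\nabla_x\cdot u={}&y\cdot K^{(0)}w-(y\times B^{(0)})\cdot u\\
&+\tfrac12\big(\sigma\cdot B(x_+)\,w-w\,\sigma\cdot B(x_-)\big)+\cC .
\end{split}
\end{equation}
In the mean field model $K=E$ and $\cC=0$. In the many-body model
$K=E-\nabla W*\varrho$ and $\cC=\cC[W]$.

This calculation is valid at our level of regularity. The equation for $\gamma$
says that a vector field in $L^2_{\rm loc}(t,x,y)$ has its divergence in
$L^1_{\rm loc}$. The factor $e^{i\Phi}$ is bounded and lies in
$H^1_{\rm loc}(t,x,y)$. The product rule then follows by mollifying
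$e^{i\Phi}$.

\subsection{The Coulomb force}

We measure the terms in \eqref{eq} with the norm
$$
\|g\|_Y=\iint(1+|y|)^{-4}|g(x,y)|\,\rd x\rd y ,
$$
and we set $W^\delta(x)=(4\pi)^{-1}(x^2+\delta^2)^{-1/2}$.

\begin{lemma}\label{lm:coulomb}
We have $\|\cC[W]\|_Y\le C$ and $\|\cC[W-W^\delta]\|_Y\le C\delta^{1/10}$.
\end{lemma}

\begin{proof}
Let $U$ be radial with $|\nabla U(x)|\le k(x)$, where $k$ is radial and
non-increasing. Then
$$
h^{-1}|U(x_+-z)-U(x_--z)|\le|y|\,\big(k(x_+-z)+k(x_--z)\big).
$$
We integrate first over $y$, at fixed $x_+$ or $x_-$, and apply \eqref{wy} to
$\gamma_z$. This gives
$$
\|\cC[U]\|_Y\le C\iint k(x-z)\,\varrho_z(x)^{1/2}\varrho(z)\,\rd x\rd z .
$$
By \eqref{LT} and \eqref{cond},
$$
\int\varrho(z)\|\varrho_z\|_{5/3}^{5/3}\,\rd z\le C\e N\,\cT[\gamma]\le C,
\qquad\|\varrho_z\|_1\le C .
$$
H\"older's inequality thus yields $\|\cC[U]\|_Y\le C\|k\|_{L^{10/7}+L^2}$. For
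$U=W$ take $k=|x|^{-2}$. For $U=W-W^\delta$ take
$k=C\min\{|x|^{-2},\delta^2|x|^{-4}\}$, for which
$\|k\|_{10/7}=C\delta^{1/10}$.
\end{proof}

Each of the other terms on the right side of \eqref{eq} is bounded in
$\|\cdot\|_Y$, by the Schwarz inequality. Together with \eqref{u} this gives
\begin{equation}\label{source}
\partial_tw-i\nabla_x\cdot\nabla_yw=S_0+\nabla_x\cdot S_1,\qquad
\|S_0\|_Y\le C,\quad\|S_1\|_Y\le Ch .
\end{equation}

\section{Compactness}

\begin{lemma}\label{lm:compact}
Every sequence $w_h$ with $h\to0$ is relatively compact in
$L^2_{\rm loc}([0,\infty)\times\R^6)$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_0^\infty(0,\infty)$ and $\psi\in C_0^\infty(\R^3)$. Let
$\widetilde F=\chi(t)F$ and $a(t,x)=\int\widetilde F\psi(v)\,\rd v$. Since
$\|w\|_Y\le C$ by \eqref{wy}, the function $\chi w$ also satisfies
\eqref{source}. Therefore $(\partial_t+v\cdot\nabla_x)\widetilde F=S$, where $S$
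is the Fourier transform in $y$ of a source as in \eqref{source}. For every
$\tau>0$,
\begin{equation}\label{duhamel}
\widetilde F(t,x,v)=\frac1\tau\int_0^\tau\widetilde F(t-s,x-sv,v)\,\rd s
+\int_0^\tau\Big(1-\frac s\tau\Big)S(t-s,x-sv,v)\,\rd s .
\end{equation}
Let $P_\lambda$ be the Littlewood--Paley projection in $x$ at dyadic frequency
$\lambda\ge1$, with kernel $\lambda^3p(\lambda x)$. We estimate $P_\lambda a$ in
$(L^1+L^2)(\rd t\,\rd x)$.

The first term in \eqref{duhamel} is a Fourier multiplier in $(t,x)$ applied to
$\widetilde F$. The multiplier is bounded by
$\min\{1,2/(\tau|\omega+v\cdot\xi|)\}$, and the integral of its square against
$|\psi(v)|^2$ is at most $C/(\tau|\xi|)$. So this term contributes at most
$C(\tau\lambda)^{-1/2}$ in $L^2$.

In the second term, $S(t-s,x',\cdot)$ is tested against
$$
\psi_{x-x'}(v),\qquad \psi_z(v)=\lambda^3p\big(\lambda(z-sv)\big)\psi(v).
$$
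We have $|\widehat\psi_z(y)|\le C(1+|y|)^{-4}\|\psi_z\|_{W^{4,1}}$ and
$\int\|\psi_z\|_{W^{4,1}}\rd z\le C(1+s\lambda)^4$. An integration by parts in
the term $\nabla_x\cdot S_1$ costs a factor $\lambda$. So the second term
contributes at most $C\tau(1+\tau\lambda)^4(1+h\lambda)$ in $L^1$.

For $\lambda\le h^{-2}$ we have $h\lambda\le\lambda^{1/2}$, and the choice
$\tau=\lambda^{-10/11}$ gives
\begin{equation}\label{gain}
\|P_\lambda a\|_{L^1+L^2}\le C\lambda^{-1/22}.
\end{equation}
For $\lambda>h^{-2}$ we use \eqref{rules} in the form
$-ih\nabla_xw=u^+-u^-+h(y\times B^{(0)})w$. It shows that
$\|\nabla_xa\|_{L^1+L^2}\le C/h$. Hence
$\|P_\lambda a\|_{L^1+L^2}\le C/(h\lambda)\le C\lambda^{-1/2}$, and \eqref{gain}
holds for all $\lambda$.

By \eqref{source}, the part of $a$ with frequencies below a fixed $\lambda$ is
bounded in $W^{1,1}_{\rm loc}(t,x)$. With \eqref{gain}, this shows that $a$ is
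relatively compact in $L^1_{\rm loc}$. Since $w$ is bounded in $L^2$, the same
then holds for $\int w\,\theta(y)\,\rd y$ for every $\theta\in L^2$.

By \eqref{u}, $\nabla_yw$ is bounded in $L^1_{\rm loc}$. By the Poincar\'e
inequality, $w$ is locally within $O(\delta)$ in $L^1$ of its averages over
cubes of side $\delta$ in $y$. Hence $w$ is relatively compact in
$L^1_{\rm loc}$. The bound in $L^{8/3}$ upgrades this to $L^2_{\rm loc}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:limit}}\label{sec:ident}

By \eqref{source} and \eqref{MP}, the functions $w_h$, $E_h$ and $B_h$ are
uniformly Lipschitz in $t$ when tested against smooth functions. We pass to a
subsequence along which they converge weakly in $L^2$ for every $t$, to limits
$w,E,B$. Then $A_h(t)\to A(t)$ in $L^2_{\rm loc}$ by Rellich's theorem, and
$w_h\to w$ in $L^2_{\rm loc}(t,x,y)$ by Lemma~\ref{lm:compact}. For a density
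$m$ we write $\widehat m(x,y)=\int m(x,v)e^{iv\cdot y}\rd v$.

\subsection{The random density}

\begin{lemma}\label{lm:random}
Let $\nu$ be Lebesgue measure on $[0,T]$ or a Dirac mass. Along a further
subsequence there are probability measures $\bP_t$ on densities $0\le m\le2$,
of mass at most $\liminf\e N$, such that $\bE_tm=f(t)$ for $\nu$-almost every
$t$ and, for each fixed $y$,
\begin{align}
\iint\alpha\,\tr w_h\,\rd x\,\rd\nu&\to\iint\alpha\,\widehat f\,\rd x\,\rd\nu,
\label{one}\\
\iiint\alpha\,\tr w_{h,z}\,\varrho_h(z)\,\rd x\rd z\,\rd\nu&\to
\int\bE_t\iint\alpha\,\widehat m(x,y)\varrho_m(z)\,\rd x\rd z\,\rd\nu .\label{two}
\end{align}
Here $\alpha$ is a continuous function of $(t,x)$, respectively $(t,x,z)$, with
compact support in $x$ and tending to zero as $z\to\infty$.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{FLS}. For $Z=(q,p)$ let
$$
g_Z(x)=(\pi h)^{-3/4}e^{-|x-q|^2/(2h)+ip\cdot x/h}.
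$$
Choose random points $Z_1,\dots,Z_N$ with probability density
$\e^{-N}|\langle g_{Z_1}\otimes\dots\otimes g_{Z_N},\Psi(t)\rangle|^2$, summed
over the spins and the auxiliary index, and set $\mu_h=\e\sum_i\delta_{Z_i}$.
Fermionic annihilation operators have norm one, so the $k$-point correlation
function of the points is at most $(2/\e)^k$. Coinciding indices contribute
$O(\e)$. Hence, for $0\le\varphi\in C_c(\R^6)$,
\begin{equation}\label{moments}
\bE\Big(\int\varphi\,\rd\mu_h\Big)^k\le\Big(2\int\varphi\Big)^k+O(\e).
\end{equation}

Measures of bounded mass form a compact metrizable space in the vague topology.
Along a subsequence, the joint law of $(t,\mu_h)$, with $t$ distributed
according to $\nu$, therefore converges. We disintegrate the limit with respect
to $t$ and call the limiting random measure $\mu$. Letting $k\to\infty$ in the
limit of \eqref{moments}, for countably many $\varphi$, shows that
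$0\le\mu\le2$ almost surely. Define $m(x,v)=\mu(x,v-A(t,x))$.

Let $\kappa_h(x)=(\pi h)^{-3/2}e^{-x^2/h}$. Integration over the momenta gives
\begin{align*}
\bE\int\alpha(q)e^{ip\cdot y}\rd\mu_h
&=e^{-hy^2/4}\int(\alpha*\kappa_h)\,e^{-i\Phi_h}\tr w_h\,\rd x,\\
\bE\iint\alpha(q,q')e^{ip\cdot y}\rd\mu_h\rd\mu_h'
&=e^{-hy^2/4}\iint(\alpha*\kappa_h^{\otimes2})\,e^{-i\Phi_h}\tr w_{h,z}\,
\varrho_h(z)\,\rd x\rd z+O(\e).
\end{align*}
By \eqref{apriori} we have $\int A_h^2\varrho_h\le C$, and hence
$\bE\int p^2\rd\mu_h\le C$. The momenta can thus be cut off, and the left sides
converge after integration in $\nu$.

It remains to remove the phases. By \eqref{wy} and \eqref{cond}, both
$|\tr w_h|$ and $\int|\tr w_{h,z}|\varrho_h(z)\rd z$ are at most
$C(\varrho_h(x_+)\varrho_h(x_-))^{1/2}$. They are therefore bounded in
$L^{5/3}(\rd x)$, and the convergence just obtained is weak convergence in
$L^{5/3}(\rd\nu\,\rd x)$. On the other hand $e^{i\Phi_h}\to e^{iy\cdot A}$
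strongly in $L^{5/2}_{\rm loc}$. This proves \eqref{two}, and \eqref{one} with
$\bE_tm$ in place of $f$. Testing also in $y$ identifies $\bE_tm$ with
$\tr F(t)$.
\end{proof}

Taking $\nu=\delta_t$, we see that the bounds on $f(t)$ in (i) and the
convergence \eqref{one} hold at every fixed time. In particular
$\varrho_h(t)\wto\varrho_f(t)$.

\subsection{The current and the energy}

Fix $t$, and let $L=y\cdot\Pi$ be the generator of magnetic translations along
$y$. If $\gamma=\sum_l\lambda_l|\psi_l\rangle\langle\psi_l|$, then
\begin{equation}\label{transl}
\tr w_h(x,y)=\e\sum_l\lambda_l\,(e^{iL/2}\psi_l)(x)\cdot
\overline{(e^{-iL/2}\psi_l)(x)} .
\end{equation}
Since $\|(e^{iL/2}-e^{-iL/2})\psi\|\le\|L\psi\|$, we have for
$\chi\in C_c(\R^3)$ with $0\le\chi\le1$
$$
\int\chi\,\big(\varrho_h(x_+)+\varrho_h(x_-)-2\,{\rm Re}\tr w_h\big)\rd x
\le\e\Tr L^2\gamma .
$$
Sum over $y=se_1,se_2,se_3$ and divide by $s^2$. Let first $h\to0$, using
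\eqref{one}, and then $s\to0$ and $\chi\to1$. Fatou's lemma and \eqref{zeeman}
give
\begin{equation}\label{kin}
\iint v^2f\le\liminf\e\Tr T_h(A_h)\gamma .
\end{equation}

Next let $\varphi\in C_0^\infty(\R^3)$. By \eqref{transl},
$\int\varphi\tr w_h\,\rd x=\e\Tr(\varphi e^{iL}\gamma)+O(h|y|)$. The spectral
theorem gives
$$
|\langle\varphi\psi,(e^{iL}-1-iL)\psi\rangle|
\le\tfrac12\|L\varphi\psi\|\,\|L\psi\| .
$$
Therefore
$$
\Big|\int\varphi\,\big(\tr w_h-\varrho_h-iy\cdot j_h\big)\rd x\Big|
\le C_\varphi\big(y^2+h|y|\big).
$$
Letting $h\to0$ and then $y\to0$, and using \eqref{kin}, we find $j_h\wto j_f$.
The spin current $J_h-j_h$ is $O(h)$ as a distribution. Hence \eqref{Maxwell}
holds, and (i) is proved.

In the many-body model $\cU=\frac12\iint W(x-z)\varrho_z(x)\varrho(z)$. Apply
\eqref{two} with $y=0$ to compactly supported continuous minorants of $W(x-z)$.
For continuous $\theta(t)\ge0$, monotone convergence gives
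\begin{equation}\label{coul}
\liminf\int\theta\,\cU_h\,\rd\nu\ge
\frac12\int\theta\,\bE_t\|\nabla W*\varrho_m\|_2^2\,\rd\nu .
\end{equation}
In the mean field model the same holds with $m=f$, by weak lower
semicontinuity. The terms $\|\partial_tA_h\|_2^2$ and $\|B_h\|_2^2$ are lower
semicontinuous, and $\int V\varrho_h$ converges. Also
$$
\|E_m\|_2^2=\|\partial_tA\|_2^2+\|\nabla V\|_2^2-2\int V\varrho_m
+\|\nabla W*\varrho_m\|_2^2 .
$$
With Lebesgue measure for $\nu$, this proves the energy bound in (iii). With
$\nu=\delta_t$ and Jensen's inequality, it proves the energy bound in (ii).

If equality holds in (ii), each lower semicontinuous term converges. So
$\partial_tA_h$ and $B_h$ converge strongly. If also $\e N\to\iint f(t)$, then
$\varrho_h$ is tight. Being bounded in $L^{5/3}$, it then converges strongly in
$\dot H^{-1}$. Hence $E_h$ converges strongly, and (ii) is proved.

\subsection{The force terms}

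We test \eqref{eq} against $\varphi\in C_0^\infty((0,T)\times\R^6)$, supported
in $\{|y|\le R\}$. By \eqref{u} we have $u_h\wto-i\nabla_yw$. The functions
$K_h^{(0)}$ and $B_h(x_\pm)$ converge weakly in $L^2_{\rm loc}(t,x,y)$ to
$K(t,x)$ and $B(t,x)$, and $w_h$ converges strongly. This takes care of all
terms except the Lorentz force and $\cC$.

\medskip
{\it The Lorentz force.} Both $B_h^{(0)}$ and $u_h$ converge only weakly. We use
the averaging along the segment to remove the high frequencies of the field.
Let $b=B_h*\eta_{\delta h}$, where $\eta_r$ is a smooth mollifier supported in
the ball of radius $r$, and $0<\delta<1$. In the variable $\xi$ dual to $x$, the
average $g\mapsto g^{(0)}$ is multiplication by
$\sin(h\xi\cdot y/2)/(h\xi\cdot y/2)$. The integral of its square over
$|y|\le R$ is at most $C/(h|\xi|)$. Hence
\begin{equation}\label{high}
\iint_{|y|\le R}|B_h^{(0)}-b^{(0)}|^2\,\rd x\rd y
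\le C\sup_{r>0}\frac{\min\{1,\delta r\}^2}{r}\,\|B_h\|_2^2\le C\delta .
\end{equation}
Replacing $B_h^{(0)}$ by $b^{(0)}$ thus costs $O(\delta^{1/2})$, uniformly in
$h$.

By \eqref{u} and an integration by parts in $y$,
\begin{equation}\label{low}
\int\varphi\,(y\times b^{(0)})\cdot u_h
=i\int\nabla_y\cdot\big(\varphi\,y\times b^{(0)}\big)w_h
-h\int\varphi\,(y\times b^{(0)})\cdot(y\times B_h^{(1)})\,w_h .
\end{equation}
We have $b^{(0)}\wto B(t,x)$. The derivative $\nabla_yb^{(0)}=h(\nabla b)^{(1)}$
is bounded in $L^2_{\rm loc}$ by $C/\delta$, so it converges weakly to zero. The
first term in \eqref{low} therefore converges to
$i\int\nabla_y\cdot(\varphi\,y\times B)w$.

For the second term, note that $|b^{(0)}(x,y)|\le C_\delta M(x_+)$ for
$|y|\le R$, where
$$
M(x)=h^{-3}\int_{|x'-x|\le(R+1)h}|B_h(x')|\,\rd x' .
$$
Young's inequality gives $\|M\|_5\le Ch^{-9/10}$. By \eqref{wy},
$$
\iint M(x_+)^2|w_h|^2\le C\int M^2\varrho_h
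\le C\|M\|_5^2\|\varrho_h\|_{5/3}\le Ch^{-9/5}.
$$
So the second term is $O_\delta(h^{1/10})$. Letting $h\to0$ and then
$\delta\to0$, we conclude that
$$
(y\times B_h^{(0)})\cdot u_h\to-i(y\times B)\cdot\nabla_yw
$$
as distributions.

\medskip
{\it The Coulomb force.} By Lemma~\ref{lm:coulomb}, replacing $W$ by $W^\delta$
costs $O(\delta^{1/10})$. The difference quotient of $W^\delta$ equals
$y\cdot\nabla W^\delta(x-z)+O_\delta(h)$ for $|y|\le R$. By \eqref{two} and
dominated convergence in $y$,
$$
\tr\cC[W^\delta]\to\bE_t\big[y\cdot(\nabla W^\delta*\varrho_m)\,\widehat m\big].
$$
Now $W^\delta$ is the convolution of $W$ with an approximate identity. By
\eqref{coul}, and since $\|\widehat m\|_2\le C$, we may let $\delta\to0$ on the
right side.

\medskip
We have shown that in the mean field model
$$
i\partial_tw+\nabla_x\cdot\nabla_yw
=y\cdot E\,w+i(y\times B)\cdot\nabla_yw+\tfrac12[\sigma\cdot B,w].
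$$
In the many-body model the trace of this equation holds, with
$y\cdot E\tr w$ replaced by $\bE_t[y\cdot E_m\,\widehat m]$. The terms grow at
most polynomially in $y$, so we may take the Fourier transform. This gives
\eqref{spin}, and \eqref{weak} for smooth $\zeta$. The case of Lipschitz $\zeta$
follows by mollification and dominated convergence. This completes the proof of
Theorem~\ref{thm:limit}. \qed

\section{Existence of solutions and initial data}

This section shows that the hypotheses of our theorems can be satisfied. The
first statement is of a known type, see \cite{GNS,K}. We include the argument
for our two models.

\begin{proposition}\label{prop:quantum}
Let $\Psi(0)\in H^1$, and let $A(0)\in\dot H^1$ and $\partial_tA(0)\in L^2$ be
divergence free. Then \eqref{MP} has a global solution in either model.
\end{proposition}

\begin{proof}
Let $\Theta$ be convolution in each variable with an even mollifier at scale
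$\delta$. In the particle part of \eqref{energy}, replace $\Psi$ and $A$ by
$\Theta\Psi$ and $\Theta A$. The resulting Hamiltonian system is
$$
ih\partial_t\Psi=\Theta H\Theta\Psi,\qquad
\partial_t^2A-\Delta A=-\Theta J^\perp ,
$$
where $H$ and $J$ are evaluated at $(\Theta\Psi,\Theta A)$ and $J^\perp$ is the
divergence free part of $J$. The nonlinearity is locally Lipschitz on
$L^2\times\dot H^1\times L^2$, and the norm and the energy are conserved. So
there is a global solution.

Uniformly in $\delta$, the pair $(A,\partial_tA)$ is bounded in
$\dot H^1\times L^2$. By the Sobolev inequality, $\Theta\Psi$ is then bounded in
$H^1$ and $\partial_t\Psi$ in $H^{-1}$. If $\chi_R$ is a smooth cutoff to the
exterior of a ball of radius $R$ in $\R^{3N}$, then $[\Theta,\chi_R]$ is
$O(1/R)$ from $L^2$ to $H^1$. Hence
$\frac{\rd}{\rd t}\langle\Psi,\chi_R\Psi\rangle=O(1/R)$.

Along a sequence $\delta\to0$ we therefore have convergence of $\Theta\Psi$ in
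$L^2$ and of $A$ in $L^p_{\rm loc}$ for $p<6$, locally uniformly in time. This
suffices to pass to the limit in the equations. The limit conserves the norm
because $H$ is a symmetric form on $H^1$. The energy inequality follows by lower
semicontinuity.
\end{proof}

Local existence of smooth solutions as in Theorem~\ref{thm:main}(b) is
classical \cite{D}. For Fermi seas we have the following.

\begin{proposition}\label{prop:sea}
Let $0\le a\in C_0^\infty(\R^3)$ and $u_0\in C_0^\infty(\R^3;\R^3)$. Let $f_0$ be
twice the characteristic function of $\{|v-u_0(x)|<a(x)\}$, and let
$E_0,B_0\in H^5$ satisfy the constraints in \eqref{Maxwell}. Then there is a
regular Fermi sea with these data on some interval $[0,T]$, $T>0$.
\end{proposition}

\begin{proof}
We parametrize the Fermi surface by $v=u(t,x,\xi)$ with $\xi\in S^2$, and solve
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla_x)u=-E-u\times B,\qquad u(0)=u_0+a\xi,
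\end{equation}
together with Maxwell's equations. The current is
$j[u]=\frac12\int_{S^2}u\,(u\cdot n)$, where
$n=\partial_{\xi_1}u\times\partial_{\xi_2}u$ is the vector area element. An
integration by parts on $S^2$ shows that its variation is
$$
\delta j=2\int_{S^2}u\,(\delta u\cdot n),
$$
with no derivative on $\delta u$. Since $H^4(\R^3\times S^2)$ is an algebra, the
map $u\mapsto j[u]$ takes bounded sets of $H^5(\R^3\times S^2)$ to bounded sets
of $H^5(\R^3)$. On such sets it is Lipschitz in the $L^2$ norms. The usual
iteration for symmetric hyperbolic systems \cite{Ma} is thus bounded in $H^5$
and contractive in $L^2$ for a short time, and it gives a solution
$(u,E_*,B_*)$.

With these fields, solve \eqref{euler} by characteristics for all $|\xi|\le1$,
shrinking $T$ if necessary. The function $d=\det\nabla_\xi u$ satisfies
$\partial_td+\nabla_x\cdot(du)=0$. Hence
$$
f_*=2\int_{|\xi|\le1}d\;\delta(v-u)\,\rd\xi
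$$
solves \eqref{Vlasov} with initial value $f_0$. By Stokes' theorem its current
is $j[u]$. Let $(X,Y)(t,x,v)$ be the backward characteristic flow. Uniqueness
for the linear transport equation gives $f_*=2\cdot{\bf 1}_{\{g<0\}}$, where
$$
g=|Y-u_0(X)|-a(X)+{\rm dist}(X,\supp a).
$$
Put $G=\chi g+(1-\chi)(1+v^2/2)$, with a compactly supported cutoff
$0\le\chi\le1$ equal to one on $\{g\le1\}$. Then (R1) holds, and (R2) holds
because $\cD g=0$.

On bounded sets we have $\nabla_vX=O(t)$ and $\nabla_vY=I+O(t)$. For small $T$
and fixed $(t,x)$ we may therefore use $\eta=Y-u_0(X)$ as a coordinate in place
of $v$. In this coordinate $g-|\eta|$ has Lipschitz constant at most $1/2$. So
$g$ increases at a rate of at least $1/2$ along rays, which gives (R3).
\end{proof}

\begin{proposition}\label{prop:data}
In both cases of Theorem~\ref{thm:main} there are initial data satisfying its
assumptions. In case (a), $\Psi(0)$ can be taken to be a Slater determinant.
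\end{proposition}

\begin{proof}
All quantities are taken at $t=0$. Let $A$ be the divergence free potential of
$B_*$, which is bounded and continuous, and let $-\partial_tA$ be the divergence
free part of $E_*$. Define
$$
\gamma'=\frac1{2\e}\iint f_*\big(q,p+A(q)\big)\,|g_Z\rangle\langle g_Z|\otimes I
\;\rd q\rd p .
$$
Then $0\le\gamma'\le1$ and $\e\Tr\gamma'=\iint f_*$. Computing with the Gaussians
$g_Z$ shows that the Wigner function of $\gamma'$ tends to $\frac12f_*I$ in
$L^2$, that its kinetic energy tends to $\frac12\iint v^2f_*$, and that its
density is uniformly bounded and tends to $\varrho_{f_*}$ in $L^1$. Moreover
$\e\Tr(h^4\Delta^2\gamma')\le C$. These properties pass to any density matrix
$\gamma$ with $\gamma\le2\gamma'$ and $\e\|\gamma-\gamma'\|_1\to0$.

In case (a) we have $\e\Tr\gamma'(1-\gamma')\to0$, so the projection
$\gamma={\bf 1}(\gamma'>1/2)$ is such a density matrix. We take the
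corresponding Slater determinant. Its exchange energy is non-positive, which
gives the required upper bound on $\cE_h(0)$.

In case (b), take a finite rank $\gamma\le\gamma'$ with integer trace and
$\Tr(\gamma'-\gamma)\le2$. It is a finite convex combination of projections of
equal rank, and hence the density matrix of a mixture of Slater determinants.
\end{proof}

\end{document}
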